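# Counterexamples to measure rigidity for higher-rank diagonal actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In its standard form, the measure rigidity conjecture of Furstenberg, Katok–Spatzier and Margulis says that an ergodic probability measure for a higher-rank diagonalizable action is homogeneous, unless it is carried by an orbit with an algebraic rank-one factor. We show that this is false. We construct singular, fully supported ergodic measures for maximal split tori on $\mathrm{Sp}_4(\mathbb R)/\mathrm{Sp}_4(\mathbb Z)$ and on compact quotients of simple groups of every rank $r\ge2$. For certain diagonal $\mathbb Z^r$-actions we construct such measures for which every nontrivial element is weakly mixing. Finally, for $n\ge 3$, the full diagonal group has a proper orbit closure in $\mathrm{SL}_n(\mathbb R)/\mathrm{SL}_n(\mathbb Z)$ that is not covered by countably many submanifolds of positive codimension.

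## 1. Introduction

Let $F\subset\mathbb R$ be a totally real number field. Let $\mathbf G$ be a connected semisimple $F$-group that is compact at all other real places of $F$; for $F=\mathbb Q$ this is no condition. Put $G=\mathbf G(\mathbb R)^\circ$, let $\Gamma\subset G\cap\mathbf G(F)$ be commensurable with $\mathbf G(\mathcal O_F)$, and let $\pi:G\to X=G/\Gamma$ be the projection. Let $A\cong\mathbb R^r$ or $\mathbb Z^r$, with $r\ge2$, be a closed subgroup of the identity component of a real split torus.

### 1.1 The conjecture and previous results

Following Furstenberg's work on $\times2,\times3$ [F], Katok–Spatzier [KS] and Margulis [Mar] conjectured that such actions are rigid, apart from rank-one factors of the kind found by Rees (see [EK]). We use the following two formulations, specialized to our setting. In both, $\mu$ is an $A$-invariant ergodic probability measure.

**(M1)** [L1, Conjecture 3.6]. Let $A$ be connected. Suppose that $\mu$-almost no point lies on a closed orbit, of a closed connected group containing $A$, on which the $A$-action has a non-unipotent one-parameter flow as an algebraic factor. Then $\mu$ is homogeneous.

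**(M2)** [L2, Conjecture 4]. Let $F=\mathbb Q$. Either $\mu$ is a finite average of translates of a homogeneous measure, or $\mu$ gives positive mass to a translate of the orbit of a $\mathbb Q$-subgroup $\mathbf L$ having a nontrivial $\mathbb Q$-quotient in which the image of $A$ is not of higher rank.

The main results towards these conjectures assume positive entropy [KS, EK, EKL, EL]. For maximal tori the strongest is due to Einsiedler and Lindenstrauss [EL]. Let $\mathbf G$ be $\mathbb Q$-almost simple and $A$ a maximal split torus. If $\mu$ gives no mass to translated orbits of proper reductive $\mathbb Q$-subgroups, and some element of $A$ has positive entropy, then $\mu$ is Haar measure. The conjectures predict that the entropy assumption can be removed.

The topological analogue was disproved by Maucourant [Mau]. Further examples are due to Shapira [Sh], Lindenstrauss–Shapira [LS], Tomanov [T], and, for toral self-joinings, Lindenstrauss–Wang [LW]. In [LS] and [LW], the irregular orbit accumulates only on finitely many closed orbits of proper subgroups, so it supports no new invariant measure. Lindenstrauss and Shapira [LS, §1.1] expected that, in the space of lattices, all points with non-dense orbits lie on countably many proper subvarieties. Solan and Yifrach [SY] found non-ergodic limits of compact orbits. To our knowledge, no counterexample to (M1) or (M2) was known.

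### 1.2 Results

Call an $A$-invariant probability measure on $X$ **exotic** if it is ergodic, has full support, and is carried by a set of Hausdorff dimension at most $\dim A$. Here $\dim\mathbb Z^r=0$. In §2 we show that an exotic measure gives zero mass to the image of every proper algebraic subvariety of $\mathbf G$.

**Theorem A.** *Let $(V,Q)$ be a nondegenerate quadratic space over $F$, definite at all other real places, and let $\mathbf G=\mathrm{SO}(V)$. Suppose*
$$V_{\mathbb R}=E_1\perp\dots\perp E_r\perp E_0,\qquad r\ge2,\quad E_0\ne0,$$
*where $E_1,\dots,E_r$ are planes of signature $(1,1)$. Put $A_i=\mathrm{SO}(E_i)^\circ$ and $A=A_1\cdots A_r$. Then, for every $\Gamma$ as above, $X$ carries a continuum of exotic measures. Consequently (M1) and (M2) are false.*

The theorem includes the following cases.

- **Compact quotients in every rank.** Take $F=\mathbb Q(\sqrt2)$ and $Q=x_1^2+\dots+x_{r+1}^2-\sqrt2(y_1^2+\dots+y_r^2)$. Then $X$ is compact, $G$ is split and simple, and $A$ is a maximal connected split torus. Its action is an Anosov Weyl chamber flow.
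- The full positive diagonal group on $\mathrm{Sp}_4(\mathbb R)/\mathrm{Sp}_4(\mathbb Z)$.
- The group $\{\mathrm{diag}(s,t,t^{-1},s^{-1}):s,t>0\}$ on $\mathrm{SL}_4(\mathbb R)/\mathrm{SL}_4(\mathbb Z)$.

For the last two, use the $\mathbb Q$-isogenies $\mathrm{Sp}_4\to\mathrm{SO}(2,3)$ and $\mathrm{SL}_4\to\mathrm{SO}(3,3)$ obtained from the exterior square. Their kernel $\{\pm1\}$ lies in the lattice. In particular, the entropy hypothesis in [EL] cannot be removed.

One might try to repair the conjecture by allowing *measurable* rank-one factors, or by assuming that each nontrivial element acts ergodically. For $\mathbb Z^r$-actions this also fails.

Let $K=\mathbb Q(\sqrt5)$, $R=\mathcal O_K$ and $\varepsilon=(3+\sqrt5)/2$. For $n\ge3$ take $\mathbf G=\mathrm{Res}_{K/\mathbb Q}\mathrm{PGL}_n$, so that $G=\mathrm{PSL}_n(\mathbb R)^2$. Put
$$\Gamma=G\cap\mathrm{PGL}_n(R),\qquad A=\{[\mathrm{diag}(\varepsilon^{k_1},\dots,\varepsilon^{k_n})]:k_i\in\mathbb Z\}\cong\mathbb Z^{n-1}.$$
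Let $x_0$ be the identity coset. The set $X_K=\mathrm{SL}_n(K)x_0$ is dense in $X$ and is a union of finite $A$-orbits.

**Theorem B.** *Let $\mathcal M$ be the closure, among probability measures on $X$, of the convex set of finitely supported $A$-invariant probability measures on $X_K$.*

1. *Measures on single finite orbits are dense in $\mathcal M$.*
2. *A residual subset of $\mathcal M$ consists of exotic measures for which every $b\in A\setminus\{1\}$ is weakly mixing.*

For these measures, $A$ acts faithfully on every nontrivial measurable factor.

Our last result refutes the expectation of [LS] described above.

**Theorem C.** *Let $n\ge3$, $X=\mathrm{SL}_n(\mathbb R)/\mathrm{SL}_n(\mathbb Z)$, and let $A$ be the full positive diagonal group. Let $B\subset X$ be any compact set disjoint from the closed orbit $A\mathbb Z^n$. There is an orbit closure $C=\overline{Ax}$, disjoint from $B$, such that every $C^1$ submanifold of $X$ of positive codimension meets $C$ in a meagre subset of $C$. In particular, outside any countable union of such submanifolds there is a point whose orbit closure is $C$.*

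### 1.3 Scope and method

Margulis' original wording, as recorded in [L1, Conjecture 3.5], excludes rank-one factors at *every* point of the support. The spaces in Theorem A contain closed orbits with rank-one factors. That wording therefore makes no assertion about fully supported measures on them, and we do not contradict it. We also do not settle Furstenberg's $\times2,\times3$ conjecture, Littlewood's conjecture, or the classification of invariant probability measures in the setting of Theorem C.

The main observation is that a periodic orbit may lie in several different closed orbits with rank-one factors. Inside one of them we replace it by a much longer periodic orbit with almost the same distribution. The new orbit again lies in several such closed orbits, so we can continue in another direction. The limit measure gives no mass to any of them.

The use of a single rank-one suborbit goes back to Rees. The Baire category argument follows Sigmund [Si1, Si2]. The successive rational approximations in §5 are in the tradition of Khintchine's singular vectors (see [W]), and the matrix identity used there underlies the folding lemma for continued fractions.

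Besides standard facts about arithmetic groups, we use two results from rank-one dynamics.

**(S1)** For the geodesic flow of a finite-area hyperbolic surface, the measures on single periodic orbits are weakly dense among all invariant probability measures [Si2, CS].

**(S2)** Let $T$ be a hyperbolic toral automorphism and $\nu$ an invariant probability measure. There are points $s_M$ with $T^Ms_M=s_M$ whose orbit measures converge to $\nu$ as $M\to\infty$.

In (S2), density of periodic measures is proved in [Si1]. All large periods are available by Bowen's specification property [B]: for each $\delta>0$ there is $k$ such that every orbit segment of length $M-k$ is $\delta$-shadowed by a point fixed by $T^M$.

## 2. Two general lemmas

Let $\mathcal P(X)$ be the space of Borel probability measures on $X$, with the weak topology defined by bounded continuous functions. It is completely metrizable, also when $X$ is noncompact. All closures of sets of measures are taken in $\mathcal P(X)$. Fix a countable, uniformly dense set $\mathcal D\subset C_c(X,\mathbb R)$.

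**Lemma 2.1.** *Let $\mathcal F$ be a nonempty set of $A$-invariant probability measures, each carried by finitely many compact orbits, and let $\mathcal M=\overline{\mathcal F}$. Suppose that:*

*(a) ergodic measures are dense in $\mathcal M$;*

*(b) for every nonempty open $O\subset X$, the measures with $\mu(O)>0$ are dense in $\mathcal M$.*

*Then exotic measures are residual in $\mathcal M$, and there is a continuum of them.*

*Proof.* All measures in $\mathcal M$ are invariant. Let $S_kf$ be the average of $f$ over a box of side $k$ in $A$. By the mean ergodic theorem, $\mu$ is ergodic if and only if
$$\inf_k\operatorname{Var}_\mu(S_kf)=0\qquad\text{for all }f\in\mathcal D.$$
Each variance is continuous in $\mu$. So ergodicity is a $G_\delta$ condition, and it is residual by (a).

The condition $\mu(O)>0$ is open. Applying (b) to a countable base shows that full support is residual.

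Let $\mathcal U_k$ consist of the measures that give mass greater than $1-2^{-k}$ to some finite union of open balls $B_j$ satisfying
$$\sum_j(\operatorname{diam}B_j)^{\dim A+1/k}<2^{-k}.$$
This set is open and contains $\mathcal F$. If $\mu\in\bigcap_k\mathcal U_k$, the limit superior of the corresponding unions has full measure and Hausdorff dimension at most $\dim A$.

Thus exotic measures are residual. They and $\mathcal F$ are disjoint dense subsets of $\mathcal M$, so $\mathcal M$ has no isolated points. A residual subset of a nonempty perfect Polish space has the cardinality of the continuum. ∎

**Lemma 2.2.** *If $\mu$ is ergodic and has full support, then $\mu(\pi(Z\cap G))=0$ for every proper Zariski closed subset $Z\subset\mathbf G(\mathbb C)$.*

*Proof.* Lift $\mu$ to a Radon measure $\tilde\mu$ on $G$, invariant under $A$ on the left and $\Gamma$ on the right. Suppose the lemma fails. Choose a proper irreducible subvariety $Z$ of least dimension with $\tilde\mu(Z\cap G)>0$. Distinct varieties of the form $aZ\gamma$ have null intersection, so there are only countably many of them.

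Consider the group
$$\Delta=\{\gamma\in\Gamma:Z\gamma=aZ\text{ for some }a\in A\}.$$
Since $A$ is abelian, $[\Delta,\Delta]$ preserves $Z$. Since $\mathbf G$ is perfect and $Z$ is proper, $\Delta$ is not Zariski dense. By Chevalley's theorem, some $F$-representation contains an $F$-rational vector $v$ whose line is preserved by $\Delta$ but not by $\mathbf G$.

The $\Gamma$-orbit of any $F$-rational vector has finitely many points in each bounded set, because it lies in an $\mathcal O_F$-lattice and its other Galois conjugates are bounded. Hence $\Delta$ acts on $v$ by $\pm1$. Replacing $v$ by $v\otimes v$, we may assume that $v$ is fixed by $\Delta$ but not by $G$.

Put $W=A(Z\cap G)$. For $\gamma\notin\Delta$, the set $W\cap W\gamma$ is null. Therefore
$$\pi(g)\longmapsto gv\qquad(g\in W)$$
defines a measurable $A$-equivariant map almost everywhere on the invariant set $\pi(W)$, which has positive measure. Every element of $A$ is diagonalizable with positive eigenvalues, so its recurrent vectors are fixed. Poincaré recurrence, applied to a countable dense subset of $A$, shows that $gv$ is $A$-fixed for almost every $g\in W$.

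Almost every orbit is dense, so we may choose such a $g$ with $Ag\Gamma$ dense in $G$. Then $\Gamma g^{-1}Ag$ is dense too, and
$$Gv\subset\overline{\Gamma g^{-1}Agv}=\Gamma v.$$
As $G$ is connected, it fixes $v$. This is a contradiction. ∎

**Why exotic measures contradict the conjectures.** A homogeneous probability measure is the invariant volume on a closed orbit. A finite average of these has full support only if one of the orbits is open. Thus an exotic measure is not such an average.

If $\mathbf G$ is $\mathbb Q$-almost simple, Lemma 2.2 forces $\mathbf L=\mathbf G$ in (M2). Every nontrivial $\mathbb Q$-quotient of $\mathbf G$ has finite kernel, so $A$ remains of higher rank in it. Hence (M2) fails.

For (M1), almost every orbit is dense, so the only closed orbit to consider is $X$ itself. If $G$ is simple and $\dim A\ge2$, this has no rank-one algebraic factor. Hence (M1) fails. In Theorem A we have $\dim V\ge5$, so $\mathbf G$ is absolutely almost simple.

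## 3. Proof of Theorem A

Call $x=g\Gamma$ **rational** if the planes $g^{-1}E_1,\dots,g^{-1}E_r$ are defined over $F$. Then $g^{-1}E_0$ is defined over $F$ as well. Call $x$ **special** if each of $A_1x,\dots,A_rx$ is a circle. For special $x$, the orbit $Ax$ is compact. Let $\mu_x$ be its invariant probability measure, which is ergodic.

If a nontrivial $a\in A_i$ fixes $g\Gamma$, then $g^{-1}ag\in\Gamma$ and
$$g^{-1}E_i=\operatorname{im}(g^{-1}ag-1).\tag{3.1}$$
So this plane is defined over $F$. In particular, special points are rational.

### Hyperbolic surfaces through a rational point

Let $x=g\Gamma$ be rational. Call $e\in E_0$ **admissible** for $x$ if $Q(e)\ne0$ and $g^{-1}e\in V$. Admissible vectors are dense in $E_0$. For such a vector and $1\le i\le r$, put
$$H=H_{i,e}=\mathrm{SO}(E_i\oplus\mathbb Re)^\circ\cong\mathrm{PSL}_2(\mathbb R),$$
acting trivially on the orthogonal complement. This group contains $A_i$ as a diagonal subgroup. For $1\le j\le r$ with $j\ne i$, it fixes $E_j$ pointwise and commutes with $A_j$.

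The group $g^{-1}Hg$ comes from an $F$-rational ternary subspace. By the Borel–Harish-Chandra theorem, the stabilizer of $x$ in $H$ is a lattice. Choose a torsion-free subgroup $\Lambda$ of finite index in it, and put
$$Y=H/\Lambda,\qquad \iota:Y\to X,\qquad \iota(h\Lambda)=hx.$$
The $A_i$-action on $Y$ is the geodesic flow of a finite-area hyperbolic surface.

**Lemma 3.1.** *Special points exist.*

*Proof.* An orthogonal basis of $V$ provides $r$ mutually orthogonal $F$-planes of signature $(1,1)$. By Witt's theorem, some $g\in\mathrm O(V_{\mathbb R})$ maps them to $E_1,\dots,E_r$. Since $\mathrm O(E_1)$ meets every component of $\mathrm O(V_{\mathbb R})$, we may take $g\in G$. Thus rational points exist.

Given a rational $x$ and an index $i$, choose an admissible $e$ and an element $h\in H_{i,e}$ such that $A_ihx$ is a circle. The point $hx$ is rational, by (3.1) and because $h$ fixes the other planes. If $A_jx$ is a circle for some $j\ne i$, then so is $A_jhx=hA_jx$. Performing this operation for $i=1,\dots,r$ gives a special point. ∎

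**Lemma 3.2.** *Let $x$ be special, let $e$ be admissible for $x$, and let $h\in H_{i,e}$. There are special points $x_k$ such that*
$$x_k\to hx\qquad\text{and}\qquad\mu_{x_k}\to\mu_x.$$

*Proof.* Parametrize $A_j$ as $a_j(t)$, and let $T_j>0$ be the period of $x$. For $j\ne i$, the element $a_j(T_j)$ commutes with $H$ and fixes $x$. It therefore fixes every point of $\iota(Y)$.

Let $P=\prod_{j\ne i}a_j([0,T_j))$. Define a continuous map $\Phi:\mathcal P(Y)\to\mathcal P(X)$ by
$$\Phi(\nu)=\frac1{|P|}\int_P a_*\iota_*\nu\,da.$$
If $y\in Y$ is $A_i$-periodic, with orbit measure $\nu_y$, then $\iota(y)$ is special and $\Phi(\nu_y)=\mu_{\iota(y)}$. The identity coset $y_0\in Y$ is periodic, and $\Phi(\nu_{y_0})=\mu_x$.

Let $m_Y$ be the Haar probability measure on $Y$, and let $O_k$ be the open ball of radius $1/k$ about $h\Lambda$. The invariant measure
$$(1-1/k)\nu_{y_0}+(1/k)m_Y$$
gives positive mass to $O_k$. So does every measure sufficiently close to it. By (S1), we can therefore choose periodic points $y_k\in O_k$ with $\nu_{y_k}\to\nu_{y_0}$. Take $x_k=\iota(y_k)$. ∎

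### Conclusion

Let
$$\Omega=\overline{\{(x,\mu_x):x\text{ special}\}}\subset X\times\mathcal P(X),$$
and let $G$ act on the *first coordinate only*. We claim that $\Omega$ is $G$-invariant.

Write $Q(u)=\langle u,u\rangle$, and let $u\wedge v\in\mathfrak{so}(V_{\mathbb R})$ be the map $z\mapsto\langle v,z\rangle u-\langle u,z\rangle v$. Fix $u\in E_i$ with $i\ge1$. For special $x$, Lemma 3.2 gives
$$(\exp(u\wedge e)x,\mu_x)\in\Omega$$
whenever $e$ is admissible for $x$. By density this holds for every $e\in E_0$. By continuity, $\exp(u\wedge e)$ maps $\Omega$ into itself, and so does its inverse.

The stabilizer of $\Omega$ is thus a closed subgroup whose Lie algebra contains $U\wedge E_0$, where $U=E_1\oplus\dots\oplus E_r$. For $u,v\in U$ and $e,e'\in E_0$,
$$[u\wedge e,v\wedge e]=-Q(e)\,u\wedge v,\qquad [u\wedge e,u\wedge e']=-Q(u)\,e\wedge e'.$$
Both $U$ and $E_0$ contain non-isotropic vectors, so $U\wedge E_0$ generates $\mathfrak{so}(V_{\mathbb R})$. This proves the claim.

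It follows that $(y,\mu_x)\in\Omega$ for every $y\in X$ and every special $x$. Hence every nonempty open set $O$ contains special points $x_k$ with $\mu_{x_k}\to\mu_x$, and these satisfy $\mu_{x_k}(O)>0$. Both hypotheses of Lemma 2.1 hold for $\mathcal F=\{\mu_x:x\text{ special}\}$. This proves Theorem A. ∎

## 4. Proof of Theorem B

Let $\mathcal F$ be the set of finitely supported $A$-invariant probability measures on $X_K$. The main step is the following.

**Proposition 4.1.** *Let $b\in A\setminus\{1\}$ and $q\in\mathbb N$. Every $\lambda\in\mathcal F$ is a limit of measures in $\mathcal F$, each uniform on a single finite $b$-orbit of cardinality prime to $q$.*

We first express $\lambda$ as the distribution of a random product of elementary matrices. We then move the denominators of the factors to disjoint sets of primes, so that the factors commute. Finally we apply (S2) to each factor separately.

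### 4.1 Notation

Let $\mathbb A=\prod'_pK_p$ be the finite adeles of $K$, indexed by rational primes, with $K_p=K\otimes\mathbb Q_p$. Let $\widehat R=\prod_pR_p$ be the integral adeles. An adele is *supported on* a set of primes if its other components are zero. Let $\Theta$ be the closure of $\varepsilon^{\mathbb Z}$ in $\widehat R^\times$. It is a profinite group.

By strong approximation,
$$X_K=\mathrm{SL}_n(K)/\mathrm{SL}_n(R)=\mathrm{SL}_n(\mathbb A)/\mathrm{SL}_n(\widehat R).$$
Thus $\mathrm{SL}_n(\mathbb A)$ acts on the set $X_K$ with open stabilizers. The compact group $\mathrm{GL}_n(\widehat R)$ acts on $X_K$ by conjugation, also with open stabilizers. This conjugation action extends the action of $A$, because $A$ fixes $x_0$.

A *root* is a pair $\alpha=(i,j)$ with $i\ne j$. Put $u_\alpha(t)=1+te_{ij}$. For distinct $i,j,k$,
$$u_{ij}(st)=u_{ik}(s)\,u_{kj}(t)\,u_{ik}(-s)\,u_{kj}(-t).\tag{4.1}$$

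For $D\in\mathbb N$, let $\mathbb T_D=(K\otimes\mathbb R)/DR$. Multiplication by $\varepsilon$ is a hyperbolic automorphism of this two-dimensional torus. For $t\in\mathbb A$, write $[t]$ for its class in
$$\mathbb A/D\widehat R=K/DR\subset\mathbb T_D.$$
The following observation connects the adelic action with the real topology.

**(∗)** Given a root $\alpha$ and finitely many points $y\in X_K$, the group $u_\alpha(D\widehat R)$ fixes them all if $D$ is sufficiently divisible. Then $u_\alpha(t)y$ depends only on $[t]$. Moreover $[t]\mapsto u_\alpha(t)y$ extends to a continuous map $\mathbb T_D\to X$, given by the real root group.

A **word** is a product
$$w=u_{\alpha_1}(t_1)\cdots u_{\alpha_m}(t_m)$$
with fixed roots and random coefficients in a compact subset of $\mathbb A$, subject to two conditions:

- the vectors $\mathbf t_\alpha=(t_l:\alpha_l=\alpha)$ belonging to the different roots are independent;
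- the law of each $\mathbf t_\alpha$ is invariant under scalar multiplication by $\varepsilon$, and hence by $\Theta$.

Let $\mu_w$ be the law of $wx_0$. It has finite support. Conjugation by an element of $A$ multiplies each $\mathbf t_\alpha$ by a power of $\varepsilon$, so $\mu_w\in\mathcal F$.

### 4.2 Every measure in $\mathcal F$ comes from a word

Write $b=[\mathrm{diag}(\varepsilon^{b_1},\dots,\varepsilon^{b_n})]\ne1$.

**Lemma 4.2.** *Every $\lambda\in\mathcal F$ equals $\mu_w$ for a word that uses only roots $(i,j)$ with $b_i\ne b_j$.*

*Proof.* Consider a walk $i=v_0\to v_1\to\dots\to v_k=j$ along the directed cycle $1\to2\to\dots\to n\to1$, with $i\ne j$. For any $c_1,\dots,c_k\in\mathbb A$, the matrix $u_{ij}(c_1\cdots c_k)$ is a product of matrices $u_{v_{h-1}v_h}(\pm c_h)$, in a pattern depending only on the walk. Indeed, if $k\ge2$, some intermediate vertex differs from both $i$ and $j$, because $n\ge3$. Split the walk there, apply (4.1), and use induction.

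Choose a random element $\xi\in\mathrm{SL}_n(K)$ with finitely many values such that $\xi x_0$ has law $\lambda$. Elementary matrices generate $\mathrm{SL}_n(K)$. Allowing zero coefficients, we can therefore write
$$\xi=\prod_lu_{i_lj_l}(s_l)$$
with a fixed sequence of roots, each $s_l$ being a function of $\xi$.

Let $\theta_1,\dots,\theta_n$ be independent Haar-random elements of $\Theta$, independent of $\xi$. Give the edge leaving $i$ the label $\theta_i$. Put
$$z=\theta_1\cdots\theta_n,\qquad d_i=\theta_i\cdots\theta_{n-1}\ \ (d_n=1),\qquad d=\mathrm{diag}(d_1,\dots,d_n).$$
If a walk from $i$ to $j$ crosses the edge $n\to1$ exactly $N$ times, the product of its labels is $z^Nd_i/d_j$.

Fix $N\ge1$. For each $l$, take such a walk from $i_l$ to $j_l$, and multiply the label of one crossing of $n\to1$ by $s_l$. The first paragraph then expresses
$$w=\prod_lu_{i_lj_l}\big(z^Ns_l\,d_{i_l}/d_{j_l}\big)=d\Big(\prod_lu_{i_lj_l}(z^Ns_l)\Big)d^{-1}$$
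as a product of elementary matrices. The coefficients of the root $(i,i+1)$ are $\pm\theta_i$. Those of $(n,1)$ are $\pm\theta_n$ or $\pm s_l\theta_n$. Thus $w$ is a word.

As $N$ becomes sufficiently divisible, $z^N$ tends uniformly to $1$. So we can choose $N$ such that $\prod_lu_{i_lj_l}(z^Ns_l)x_0=\xi x_0$ always holds. Then $wx_0$ is the image of $\xi x_0$ under conjugation by $d$. The matrix $d$ is independent of $\xi$. It lies in the closure of $\{\mathrm{diag}(\varepsilon^{k_1},\dots,\varepsilon^{k_n})\}$, so it preserves $\lambda$. Hence $\mu_w=\lambda$.

It remains to eliminate each root $(i,j)$ with $b_i=b_j$. Since $b\ne1$, there is $k$ with $b_k\ne b_i$. Take a new independent Haar-random $\theta\in\Theta$, and replace every factor $u_{ij}(t_l)$ by
$$u_{ik}(\theta)\,u_{kj}(t_l)\,u_{ik}(-\theta)\,u_{kj}(-t_l).$$
The result is a word: $\theta$ now belongs to the root $(i,k)$, and $\mathbf t_{ij}$ to the root $(k,j)$. Both roots are permitted. By (4.1), its value is that of the old word with $\mathbf t_{ij}$ replaced by $\theta\mathbf t_{ij}$. Its law is therefore unchanged. ∎

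### 4.3 Moving denominators to new primes

**Lemma 4.3.** *Let $D\in\mathbb N$ and $\delta>0$. There are a finite set $S'$ of primes not dividing $D$ and a continuous map $\psi:D^{-1}\widehat R\times\Theta\to\mathbb A$, with values supported on $S'$, such that:*

1. *$\psi(\varepsilon t,\varepsilon\theta)=\varepsilon\psi(t,\theta)$;*
2. *for $\theta$ outside a set of Haar measure less than $\delta$, and for all $t$, the points $[\psi(t,\theta)]$ and $[t]$ are within distance $\delta$ in $\mathbb T_D$.*

*Proof.* Let $\Sigma\subset D^{-1}R$ be a set of representatives for the finite group $D^{-1}\widehat R/D\widehat R$. Let $s=s(t,\theta)\in\Sigma$ represent $\theta^{-1}t$.

Choose $M_0\ge1$ with $\varepsilon^{M_0}\equiv1\pmod{D^2}$. For a large integer $\ell\equiv1\pmod{D^2}$, put
$$M=M_0\ell,\qquad c=\frac{\varepsilon^M-1}{\varepsilon^{M_0}-1}=\sum_{j=0}^{\ell-1}\varepsilon^{jM_0}.$$
Then $c\equiv1\pmod{D^2}$. Let $S'$ be the set of primes dividing the norm of $c$. None of them divides $D$.

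Define $\psi(t,\theta)$ to be the part of $\theta s(1-1/c)$ supported on $S'$. This map is continuous and satisfies (1). At a prime $p\notin S'$, the element $\theta s(c-1)/c$ lies in $DR_p$. Since $[t]=[\theta s]$, it follows that
$$[t]-[\psi(t,\theta)]=[\theta s/c].$$

Fix $s\in\Sigma$. We have $(\varepsilon^M-1)s/c=(\varepsilon^{M_0}-1)s\in DR$. So, for Haar-random $\theta$, the point $[\theta s/c]$ has the same law as $[\varepsilon^ks/c]$ with $k$ uniform in $\{0,\dots,M-1\}$.

The Galois conjugate of $\varepsilon$ is $\varepsilon^{-1}$. Hence the two real embeddings of $\varepsilon^ks/c$ are
$$O(\varepsilon^{k-M})\qquad\text{and}\qquad O(\varepsilon^{-k}),$$
with constants independent of $\ell$. Only boundedly many $k$ give a point at distance at least $\delta$ from zero. Since $\Sigma$ is finite, (2) holds for large $\ell$. ∎

Call a word **separated** if no root occurs twice and its coefficients are supported on fixed, pairwise disjoint finite sets of primes. The factors of a separated word commute in $\mathrm{SL}_n(\mathbb A)$.

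**Lemma 4.4.** *For every word $w$, the measure $\mu_w$ is a limit of measures of separated words using the same roots.*

*Proof.* Choose a finite set $S$ of primes outside which all coefficients are integral. Replacing each coefficient by its part supported on $S$ does not change $wx_0$.

We modify the coefficients from left to right. Suppose that $t_1,\dots,t_{l-1}$ are already supported on pairwise disjoint finite sets that avoid $S$, while $t_l,\dots,t_m$ are supported on $S$. The $l$-th factor commutes with those on its left. Hence
$$wx_0=u_{\alpha_l}(t_l)y,$$
where $y$ is obtained by omitting that factor. The point $y$ takes finitely many values.

Choose $D$ as in (∗) for these values, divisible by all primes used so far, and such that $Dt_l\in\widehat R$. Take a new independent Haar-random $\theta$, and replace $t_l$ by $\psi(t_l,\theta)$ from Lemma 4.3. By property (1), the result is a word.

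The new coefficient is supported on new primes. The new point is therefore $u_{\alpha_l}(\psi(t_l,\theta))y$. By property (2) and uniform continuity in (∗), it can be made arbitrarily close to the old point, with probability arbitrarily close to one. So its law changes as little as we wish.

After $m$ steps all supports are disjoint and all factors commute. Merging the factors with equal roots gives a separated word. ∎

### 4.4 Proof of Proposition 4.1

By Lemmas 4.2 and 4.4, it suffices to approximate $\mu_w$ for a separated word $w=\prod_\alpha u_\alpha(t_\alpha)$ that uses only roots $(i,j)$ with $b_i\ne b_j$.

For a prime $M$, let $P_M$ be the set of primes dividing the norm of $\varepsilon^M-1$. The number $\varepsilon-1=(1+\sqrt5)/2$ is a unit. Hence $\varepsilon$ has order exactly $M$ modulo every prime ideal dividing $\varepsilon^M-1$, and such an ideal has norm greater than $M$. Thus $P_M$ avoids any given finite set once the prime $M$ is large enough.

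Fix a root $\alpha$ of the word and write $wx_0=u_\alpha(t_\alpha)y$. The point $y$ takes finitely many values and is independent of $t_\alpha$. Choose $D$ as in (∗). The law $\nu$ of $[t_\alpha]$ is an $\varepsilon$-invariant probability measure on $\mathbb T_D$. By (S2), there are elements
$$s_M\in(\varepsilon^M-1)^{-1}DR$$
whose orbit measures in $\mathbb T_D$ converge to $\nu$.

Let $\tau_\alpha$ be the part of $s_M$ supported on $P_M$. Then $[\tau_\alpha]=[s_M]$ and $(\varepsilon^M-1)\tau_\alpha\in\widehat R$. Replace $t_\alpha$ by $\theta_\alpha\tau_\alpha$, where $\theta_\alpha$ is a new independent Haar-random element of $\Theta$. The law of $[\theta_\alpha\tau_\alpha]$ is the orbit measure of $[s_M]$. For large prime $M$ the word remains separated, and by (∗) its measure changes arbitrarily little.

Do this successively for all roots of the word. Use distinct primes $M_\alpha$, larger than $q$ and than every $|b_i-b_j|$. The resulting measure is the image of the uniform measure under
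$$\prod_\alpha\mathbb Z/M_\alpha\mathbb Z\longrightarrow X_K,\qquad (k_\alpha)\longmapsto\prod_\alpha u_\alpha(\varepsilon^{k_\alpha}\tau_\alpha)\,x_0.$$
In these coordinates, $b$ adds $b_i-b_j$ to $k_{ij}$. By the Chinese remainder theorem, this translation is a single cycle. The image measure is therefore uniform on one $b$-orbit, whose cardinality divides $\prod_\alpha M_\alpha$. ∎

### 4.5 Conclusion

Proposition 4.1 proves part (1) of Theorem B and hypothesis (a) of Lemma 2.1. For hypothesis (b), mix any $\lambda\in\mathcal F$ with a small multiple of the measure on the orbit of a point in $X_K\cap O$. Hence exotic measures are residual in $\mathcal M$.

Fix $b\ne1$ and $f\in\mathcal D$. Let $\sigma_\mu$ be the spectral measure of $f-\mu(f)$ for the action of $b$ on $L^2(\mu)$. Its Fourier coefficients depend continuously on $\mu$. The size of its largest atom is therefore upper semicontinuous in $\mu$. We show that this size is arbitrarily small on a dense set.

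Let $\lambda\in\mathcal F$ and $\delta>0$. Take a small convex neighborhood of $\lambda$ on which $\mu(f)$ varies by less than $\delta$. For any $L$, Proposition 4.1 gives measures $\mu_1,\dots,\mu_L\in\mathcal F$ in this neighborhood that are uniform on $b$-cycles of pairwise coprime lengths. Their average $\mu$ lies in $\mathcal F$ and in the same neighborhood, and
$$\sigma_\mu(\{1\})=\frac1L\sum_{i=1}^L\big(\mu_i(f)-\mu(f)\big)^2<\delta^2.$$
A number $\zeta\ne1$ is an eigenvalue for at most one of these cycles, so
$$\sigma_\mu(\{\zeta\})\le4\|f\|_\infty^2/L.$$

It follows that $\sigma_\mu$ is atomless for a residual set of $\mu\in\mathcal M$. Intersecting over the countably many $f$ and $b$ proves part (2). ∎

## 5. Proof of Theorem C

Let $x_0=\mathbb Z^n$, and let $N$ be the group of monomial matrices in $\mathrm{SL}_n(\mathbb R)$. Then $N=N_{\mathbb Z}A$, where $N_{\mathbb Z}=N\cap\mathrm{SL}_n(\mathbb Z)$ is finite. In particular $Nx_0=Ax_0$.

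A lattice $y\in\mathrm{SL}_n(\mathbb Q)x_0$ has a nonzero vector on each coordinate axis. By Mahler's criterion, its orbit map $N\to X$ is proper.

For a root $\alpha=(i,j)$, let $w_\alpha(M)\in N$ be the identity outside the coordinates $i,j$, and equal to
$$\begin{pmatrix}0&1/M\\-M&0\end{pmatrix}$$
in those coordinates. Direct multiplication gives, for $w=w_\alpha(M)$,
$$u_{ij}(1/M)\,u_{ji}(-M)=w\,u_{ij}(-1/M)=u_{ji}(M)\,w.\tag{5.1}$$

**Lemma 5.1.** *Let $y\in\mathrm{SL}_n(\mathbb Q)x_0$, let $B'$ be a compact set disjoint from $Ny$, and let $\alpha$ be a root. There are arbitrarily large integers $M$ such that $y'=u_\alpha(1/M)y$ satisfies*
$$Ny'\cap B'=\varnothing,\qquad w_\alpha(M)^{-1}y'=u_\alpha(-2/M)y'.$$

*Proof.* Restrict $M$ to the multiples of an integer $D\ge1$ such that $u_{ji}(D)y=y$. The second assertion then follows from (5.1).

For the first, replace $B'$ by $N_{\mathbb Z}B'$. It then suffices to show that $Ay'\cap B'=\varnothing$ for large $M$. Suppose instead that $ay'\in B'$ along a sequence $M\to\infty$, with $a=\mathrm{diag}(a_1,\dots,a_n)$ depending on $M$. Put $t=a_i/(a_jM)$. By (5.1),
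$$ay'=u_{ij}(t)\,ay=u_{ji}(1/t)\,awy.$$

If $t\le1$ along a subsequence, then $ay$ stays in a compact set. By properness, so does $a$. Hence $t\to0$, and a limit point of $ay'$ lies in $Ny\cap B'$.

If $t\ge1$ along a subsequence, then in the same way $aw$ stays in a compact subset of $N$. Its entries $a_i/M$ and $-a_jM$ are then bounded above and below in absolute value. Hence $a_i/a_j\asymp M^2$ and $1/t\to0$. Again a limit point lies in $Ny\cap B'$. Both cases contradict the hypothesis. ∎

Choose a compact neighborhood $B'$ of $B$ disjoint from $Nx_0$, and a sequence of roots $\alpha_k$ in which every root occurs infinitely often. Apply Lemma 5.1 repeatedly to obtain
$$x_k=u_{\alpha_k}(1/M_k)\,x_{k-1},\qquad Nx_k\cap B'=\varnothing,\qquad M_1\ge2,\quad M_{k+1}\ge M_k^4.$$
The points $x_k$ converge to a point $x$, and $x=g_kx_k$ with $g_k=1+O(M_k^{-4})$. The orbit $Nx$ avoids the interior of $B'$. Thus $C=\overline{Ax}$ is disjoint from $B$.

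Put $w_k=w_{\alpha_k}(M_k)$. Since $\|w_k^{\pm1}\|=M_k$, Lemma 5.1 gives
$$w_k^{-1}x=(w_k^{-1}g_kw_k)\,u_{\alpha_k}(-2/M_k)\,g_k^{-1}x=\Big(1-\frac2{M_k}e_{\alpha_k}+O(M_k^{-2})\Big)x.\tag{5.2}$$

We claim that these points belong to $C$. Fix a root $\alpha$ and put $\omega=w_\alpha(1)^{-1}$. This element has order four and normalizes $A$. Whenever $\alpha_k=\alpha$, we have $w_k^{-1}\in\omega A$, so $w_k^{-1}x\in\omega C$. By (5.2), $x\in\omega C$. Since $\omega C$ is closed and $A$-invariant, $C\subset\omega C$. Iterating four times gives $C=\omega C$, which proves the claim.

Suppose an embedded $C^1$ submanifold contains a neighborhood of $x$ in $C$. Its tangent space at $x$ contains the directions of $A$. By (5.2), it also contains every root direction $e_\alpha$. The submanifold therefore has full dimension. By translation, the same holds at every point of the dense subset $Ax\subset C$.

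Consequently, a compact subset of an embedded submanifold of positive codimension meets $C$ in a closed set with empty relative interior. Every submanifold of positive codimension is a countable union of such compact sets, so its intersection with $C$ is meagre. Finally, the points whose orbits are dense in $C$ form a dense $G_\delta$ subset of $C$. Baire's theorem gives the last assertion of Theorem C. ∎
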